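# The classification of harmonic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete simply connected harmonic manifold is a Euclidean space, a symmetric space of rank one or a Damek–Ricci space. We first use the mean value property to constrain the volume density, and then study the limits of the manifold along geodesic rays. As an application, we find the dimensions in which the Lichnerowicz conjecture is true.

## 1. Introduction

In [AMPS], Anker, Martinot, Pedon and Setti solve the shifted wave equation on Damek–Ricci spaces by means of Ásgeirsson's mean value theorem. Spherical means turn wave propagation into a problem in one radial variable, which involves nothing but the volume density $\theta$. Brammen [Br] showed that the method works on noncompact harmonic manifolds in general. Here we use a related radial reduction, through the mean value property of eigenfunctions. A wave which is determined by $\theta$ can also be computed by letting it cross an intermediate sphere, and comparing the two answers restricts $\theta$. This is the first step in a classification of harmonic manifolds.

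Recall that a complete Riemannian manifold is *harmonic* if its volume density in polar coordinates depends only on the radius. The Lichnerowicz conjecture predicted that such manifolds are flat or locally symmetric of rank one. It holds in dimension at most 5 [Wa, N], for compact universal covers [Sz], and for compact manifolds of negative curvature [BCG]. The Damek–Ricci spaces [DR] are counterexamples from dimension 7 on, and Heber [He] proved that there is no other homogeneous one.

Much less was known without homogeneity. The density is an exponential polynomial [N], and Ramachandran and Ranjan [RR] characterized complex and quaternionic hyperbolic spaces by their density under holonomy assumptions. Knieper and Peyerimhoff [KP] ask whether nonhomogeneous harmonic manifolds exist; see also [HT]. We show that they do not (Theorem 7.3).

Several ideas come from elsewhere. Lemma 3.1 combines Nikolayevsky's finite rank argument [N] with a condition of the kind met in the study of Huygens' principle [CFV]. Lemma 4.1 combines Calabi's extension argument [Ca] with a curvature bound of Lempert and Szőke [LS]. Heber's theorem is used to identify the density.

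Section 2 gathers known facts. In Section 3 we determine $\theta$, and in Section 4 we study the Jacobi equation along a single geodesic. Section 5 shows that the limit along any ray is a Damek–Ricci space with a vertical geodesic. Section 6 deals with limits in which this geodesic points upwards, and Section 7 with the others.

## 2. Harmonic manifolds and Damek–Ricci spaces

We refer to [Be, KP] for harmonic manifolds and to [BTV] for Damek–Ricci spaces. Until Theorem 7.3, $M$ is a noncompact, nonflat, simply connected harmonic manifold of dimension $n$.

It has no conjugate points, it is Einstein and analytic, and all tensors $\nabla^jR$ are bounded in terms of $\theta$. Hence pointed manifolds with a given $\theta$ form a compact set for smooth convergence. Two of them are isometric as soon as all scalar curvature invariants agree at the base points. The function $\theta$ is an even or odd exponential polynomial [N], and it grows exponentially [RS1].

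If $Y$ is a Lagrange Jacobi tensor, invertible on $[s,t]$, then
$$\det\int_s^t(Y^*Y)^{-1}=\frac{\theta(t-s)}{\det Y(s)\,\det Y(t)}.\tag{1}$$
Along a geodesic $\gamma$, let $Y_0,Y_1$ be the Jacobi tensors with initial data $(1,0)$ and $(0,1)$, and let $F=Y_1^{-1}Y_0$. For $t>0$, $F(t)$ is the Hessian of $d(\gamma(t),\cdot)$ at $\gamma(0)$. We have
$$F'=-(Y_1^*Y_1)^{-1},\qquad \operatorname{tr}F=\frac{\theta'}\theta,\qquad \det\bigl(F(s)-F(t)\bigr)=\frac{\theta(t-s)}{\theta(s)\theta(t)}.\tag{2}$$

Write $R_v=R(\cdot,v)v$ and $R'_v=(\nabla_vR)(\cdot,v)v$. Ledger's formulae say that, for unit vectors $v$,
$$\operatorname{tr}R_v,\qquad \operatorname{tr}R_v^2,\qquad \operatorname{tr}(32R_v^3-9R_v'^{\,2})\tag{3}$$
are constants determined by $\theta$.

An algebraic curvature tensor $R$ acts symmetrically on $\Lambda^2\oplus S^2$ by $(\tilde Rh)(x,y)=\sum h_{pq}R(x,e_p,e_q,y)$, so that $\tilde R(v\otimes v)=R_v$. Set
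$$(R_1*R_2)(x,y)=\sum R_1(x,e_p,e_q,e_r)\,R_2(y,e_p,e_q,e_r).$$
By the first Bianchi identity, the partial traces of $\tilde R_1\tilde R_2$ on $\Lambda^2$ and on $S^2$ are $\frac14R_1*R_2$ and $\frac34R_1*R_2$. We use the inner product $\langle R_1,R_2\rangle=\operatorname{tr}_{\Lambda^2}\tilde R_1\tilde R_2$ and the symmetric trilinear form
$$\Psi(R_1,R_2,R_3)=27\operatorname{tr}_{\Lambda^2}\tilde R_1\tilde R_2\tilde R_3-7\operatorname{tr}_{S^2}\tilde R_1\tilde R_2\tilde R_3 .$$
On $M$, both $\Delta R$ and $|\nabla R|^2$ are functions of $R$, and
$$\Psi(R,R,R)\ \text{ is a constant determined by }\theta.\tag{4}$$
Indeed $4\Psi(R,R,R)=17\hat R-28\mathring R$ in the notation of [AS, Section 2]. So (4) follows by eliminating $|\nabla R|^2$ between the integrated third Ledger formula and Lichnerowicz's formula, both given there.

Let $\mathfrak v,\mathfrak z$ be Euclidean spaces of dimensions $m,k$, and let $Z\mapsto J_Z$ be a linear map from $\mathfrak z$ to $\mathfrak{so}(\mathfrak v)$. Consider the solvable group $S$ with metric Lie algebra $\mathbb RA\oplus\mathfrak n$, where $\mathfrak n=\mathfrak v\oplus\mathfrak z$, $\langle[X,X'],Z\rangle=\langle J_ZX,X'\rangle$, and $U=\operatorname{ad}A$ equals $\frac12$ on $\mathfrak v$ and $1$ on $\mathfrak z$. Let $a$ be the exponential of the coordinate along $A$.

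For a unit vector $V\in\mathfrak v$ and $v=A\cos\varphi+V\sin\varphi$, the operator $R_v$ equals $-\frac14$ on the normal to $v$ in the plane $(A,V)$. For $X\perp V$,
$$\begin{aligned}R_v(Z,Z)&=-|Z|^2\cos^2\varphi+\bigl(\tfrac14|J_ZV|^2-\tfrac12|Z|^2\bigr)\sin^2\varphi,\\ R_v(Z,X)&=-\tfrac34\langle J_ZV,X\rangle\cos\varphi\sin\varphi,\\ R_v(X,X)&=-\tfrac14|X|^2-\tfrac34\,|[V,X]|^2\sin^2\varphi .\end{aligned}\tag{5}$$

$S$ is a *Damek–Ricci space* if $J_Z^2=-|Z|^2$. Then
$$\theta(r)=\bigl(2\sinh\tfrac r2\bigr)^{m+k}\bigl(\cosh\tfrac r2\bigr)^k,\qquad Q=\tfrac m2+k.\tag{6}$$
Let $J_1,\dots,J_k$ correspond to an orthonormal basis of $\mathfrak z$, and put $J_0=J_A=1$. The subspace $\mathfrak e=\mathbb RA\oplus\mathfrak z$ has curvature $-1$, and
$$R(X,w)w'=-\tfrac14J_{w'}J_w^TX\qquad(X\in\mathfrak v,\ w,w'\in\mathfrak e).\tag{7}$$
The restriction of $R$ to $\mathfrak v$ is $-\frac14(\mathcal I+\sum_{a\ge1}\mathcal R^{J_a})$. Here $\mathcal I$ has constant curvature 1, while $\tilde{\mathcal R}^Jh$ equals $3JhJ^T$ on $S^2$ and $JhJ^T+\langle h,J\rangle J$ on $\Lambda^2$.

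Set $C_Zh=J_ZhJ_Z^T$, $\mathcal C=1+\sum_{a\ge1}C_a$ and $\operatorname{ad}_Z=[J_Z,\cdot\,]$. The formula for $R'$ in [BTV, Section 4.1] reads
$$R'_{sA+V+Z}=-\tfrac32\,\mathcal C\operatorname{ad}_Z(V\otimes V)\in S^2\mathfrak v.\tag{8}$$

## 3. Ásgeirsson's theorem and the density

Ásgeirsson's theorem [AMPS, Br] states that if $\Delta_xu=\Delta_yu$, then the means of $u(\cdot,y)$ on $S(x,r)$ and of $u(x,\cdot)$ on $S(y,r)$ coincide. Its proof is local. Apply it to the product of an eigenfunction and a spherical function. It follows that, if $\Delta f=\lambda^2f$ on a ball centered at $y$, the spherical means of $f$ about $y$ are $\varphi_\lambda(r)f(y)$, where $\varphi_\lambda$ depends only on $\theta$ and $\lambda$.

**Lemma 3.1.** *The function $(\theta'/\theta)^2$ has a meromorphic primitive on $\mathbb C$.*

*Proof.* Let $w$ be a primitive of $\frac12\theta^{-1/2}(\theta^{1/2})''$ on $(0,\infty)$. For large $\lambda$ there is a radial solution $\Phi$ of $\Delta\Phi=\lambda^2\Phi$ on $(0,\infty)$ with
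$$\Phi=\theta^{-1/2}e^{-\lambda r}\bigl(1-w/\lambda+O(\lambda^{-2})\bigr)$$
on $[1,6]$, and this expansion can be differentiated.

Let $s,t\in(1,2)$, $x=\gamma(-s)$, $y=\gamma(t)$ and $\Sigma=S(\gamma(2),2)$. Write $r_x,r_y$ for the distances to $x,y$. Green's formula, and the mean value property on a small sphere about $y$, give
$$\kappa(\lambda)\,\Phi(s+t)=\int_\Sigma\bigl(\Phi(r_y)\,\partial_\nu\Phi(r_x)-\Phi(r_x)\,\partial_\nu\Phi(r_y)\bigr),$$
with $\kappa(\lambda)$ independent of $s,t$.

The phase $r_x+r_y$ attains its minimum on $\Sigma$ only at $\gamma(0)$. Its Hessian there is $F(t)-F(-s)$, with determinant $\theta(s+t)/\theta(s)\theta(t)$. Laplace's method therefore yields
$$\kappa(\lambda)\bigl(1-w(s+t)/\lambda+O(\lambda^{-2})\bigr)=C\lambda^{\frac{3-n}2}\bigl(1+b(s,t)/\lambda+O(\lambda^{-2})\bigr).$$
The coefficient $b$ is a finite sum of products of a function of $s$, a function of $t$, and at most three entries of the inverse Hessian.

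Thus $w(s+t)+b(s,t)$ is constant, and $(\theta^3w)(s+t)$ is a finite sum $\sum f_j(s)g_j(t)$. So $\theta^3w$ solves a linear differential equation with constant coefficients, and it is entire. The required primitive is $8w-2\theta'/\theta$. ∎

**Lemma 3.2.** *The exponents of $\theta$ are real.*

*Proof.* Let $W$ be the primitive above and $\mathcal P$ the convex hull of the exponents. If $|\omega|=1$ and $\operatorname{Re}(\lambda\omega)$ is maximal on $\mathcal P$ at a single vertex $\lambda$, then $\theta'/\theta\to\lambda$ along $\mathbb R_+\omega$. Hence $W(\rho\omega)/\rho\to\lambda^2\omega$.

The translates of $\theta$ span a finite dimensional space. By compactness of its unit sphere, every $z\in\mathbb C$ is the center of a circle of radius in $[1,2]$ on which $|\theta'/\theta|\le C$. Two such circles meet if their centers are at distance 1. Chaining them gives
$$|W(\rho\omega)-W(\rho\omega')|\le C'(1+\rho|\omega-\omega'|)$$
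for any two directions as above and large $\rho$, with $C'$ independent of the directions.

Let $\omega,\omega'$ approach the normal to an edge from either side. We find that adjacent vertices have the same square, so $\mathcal P=[-\lambda,\lambda]$. Since $\theta$ is real and grows exponentially, $\lambda$ is real. ∎

Write the metric in polar coordinates as $dt^2+G(v,t)$, where $G=Y_1^*Y_1$ is extended by zero on $\mathbb Rv$. Let $\mathcal K$ be the field generated by the translates of $\theta$.

**Lemma 3.3.** *Each entry of $G$ satisfies a nontrivial polynomial equation with coefficients in $\mathcal K[v]$.*

*Proof.* Fix $v$, and suppose that an entry $y_1$ of $F$ is transcendental over $\mathcal K$. Take a transcendence basis $x$ of $\mathcal K$, and extend it to a transcendence basis $(x,y)$ of $\mathcal K(F)$ containing $y_1$. Near a generic $t_0$ we have $F=\hat F(x,y)$, where $\hat F$ is a real analytic algebraic germ with values in symmetric matrices.

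By (2) and algebraic independence, $\det(F(t_0)-\hat F(x,y))$ does not depend on $y$. Its Taylor term of degree $n-1$ gives
$$\det\bigl(F'(t_0)+\epsilon B\bigr)=\det F'(t_0)\quad\text{for all }\epsilon,\qquad B=\partial\hat F/\partial y_1\ne0 .$$
This is impossible, because $F'(t_0)$ is definite and $B$ is symmetric. So $F$, and hence $G$, is algebraic over $\mathcal K$.

Let $f$ be an entry of $G$. By Baire's theorem, one finite family of functions $\mu_i(t)f(v,t)^j$, with $\mu_i$ linearly independent polynomials in the translates of $\theta$, is linearly dependent for all $v$ in an open set. The Taylor coefficients of these functions at $t=0$ are polynomials in $v$. So the relevant minors vanish on the whole sphere, and Cramer's rule gives a relation with coefficients polynomial in $v$. ∎

**Theorem 3.4.** *After scaling, $\theta$ is given by (6), where either $m=0$ or $(m,k)$ are the dimensions of a Damek–Ricci space.*

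*Proof.* By Lemmas 3.2 and 3.3, $G$ is a continuous root of an equation which is definable in the o-minimal structure $\mathbb R_{\exp}$ [Wi]. By cell decomposition, $G$ is definable. So each scalar curvature invariant $I(v,t)$ is bounded and definable, and has a limit as $t\to\infty$.

There are countably many such invariants to consider. By Baire's theorem, there is $v_0$ such that each of them converges as $(v,t)\to(v_0,\infty)$. Moreover (2) gives
$$\|Y_1(t)^{-1}\|^2\le-(\theta'/\theta)'(t)\to0.\tag{9}$$
Hence balls of fixed radius centered on the ray $v_0$ are seen from the origin under angles tending to 0.

Any limit of $M$ along this ray thus has constant scalar invariants, and is homogeneous by [PTV]. It is harmonic with density $\theta$. By Heber's theorem [He, Corollary 1.2], it is a real hyperbolic or Damek–Ricci space. ∎

If $m=0$, then $(\operatorname{tr}R_v)^2=(n-1)\operatorname{tr}R_v^2$ and $M$ has constant curvature. From now on we assume (6) with $m,k\ge1$. By Lemma 3.3, $G$ is then analytic and semialgebraic in $(v,e^{t/2})$.

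## 4. The Jacobi equation along a geodesic

**Lemma 4.1.** *The sectional curvature of $M$ is at least $-1$.*

*Proof.* The matrix $P=F^{-1}=t+\frac13R_vt^3+\cdots$ is holomorphic near 0. By (2), $\det(P(t)-P(s))=\theta(t-s)/\det Y_0(t)\det Y_0(s)$. Fix a small $t_0$ in the strip $\Omega=\{0<\operatorname{Im}t<\frac\pi2\}$, so that $\operatorname{Im}P(t_0)>0$.

Let $W$ be the Cayley transform of $P$ with values in the Siegel disk, normalized by $W(t_0)=0$. Then
$$\det\bigl(1-W(t)\overline{W(s)}\bigr)=\frac{\theta(t-\bar s)\,\theta(t_0-\bar t_0)}{\theta(t-\bar t_0)\,\theta(t_0-\bar s)} .$$
The right side is holomorphic in $(t,\bar s)$ and does not vanish for $t,s\in\Omega$.

The kernel $\det(1-W\overline{W'})^{-1/2}$ is the inner product of two Gaussians in Fock space. So it is $\frac12\operatorname{tr}W\overline{W'}$ plus a positive definite kernel. Map $\Omega$ conformally onto the unit disk, with $t_0\mapsto0$. The squared norms of the Taylor coefficients of $W$ are then bounded by twice the diagonal coefficients of a series which converges on the bidisk. Hence $W$ extends to $\Omega$. It stays in the Siegel disk, since the determinant does not vanish.

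For a unit vector $X$, the function $\langle P(\frac12\log(1+z))X,X\rangle$ is therefore a Pick function. Its expansion is
$$\tfrac12z-\tfrac14z^2+\bigl(\tfrac16+\tfrac1{24}R_v(X,X)\bigr)z^3+\cdots .$$
Loewner's inequality $a_2^2\le a_1a_3$ for these coefficients gives $R_v(X,X)\ge-1$. ∎

Let $S$ be a Damek–Ricci space with density $\theta$ and curvature tensor $R^S$. For $V\in\mathfrak v$ and $w,w'\in\mathfrak e$, put $x=w+J_wV$ and $y=w'+J_{w'}V$. Let $\mathcal W$ be the space of curvature tensors $\delta$ such that
$$\delta(x,y,y,x)=0\ \text{ if }w=A,\qquad \delta(x,y,y,x)=O(|V|^2)\ \text{ for all }w,w'.\tag{10}$$

**Lemma 4.2.** *Let $R$ be the curvature tensor of $M$ in some orthonormal frame. If $\delta=R-R^S$ is small, then $\operatorname{dist}(\delta,\mathcal W)\le C|\delta|^{3/2}$.*

*Proof.* Let $v$ be a unit vector in $\mathbb RA\oplus\mathfrak v$ or in $\mathfrak e$. Then $R^S_v$ has eigenvalues $-1$ and $-\frac14$. By the first two formulae (3), the trace of $\delta_v$ on the $(-1)$-eigenspace is $O(|\delta|^2)$. By Lemma 4.1, $\delta_v\ge0$ there. So this whole block is $O(|\delta|^2)$.

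This settles the first condition in (10), and the constant term in the second one. By (7), the plane $(x,y)$ has curvature $-1+O(|V|^4)$ in $S$. Applying Lemma 4.1 with $|V|=|\delta|^{1/2}$ bounds the linear term by $C|\delta|^{3/2}$. ∎

**Lemma 4.3.** *Consider a family of geodesics in $M$ whose Jacobi operators, in parallel frames, are $-U^2+\eta(\mathcal E(t)+o(1))$ on an interval, as $\eta\to0$. Assume that $\mathcal E$ is an exponential polynomial with real exponents. Then the $\mathfrak z\mathfrak z$ block of $\mathcal E$ vanishes, its $\mathfrak v\mathfrak z$ block is constant, and its $\mathfrak v\mathfrak v$ block is*
$$e^{2t}\varepsilon^++e^{-2t}\varepsilon^-,\qquad\text{with }\ \langle\varepsilon^+,\varepsilon^-\rangle=0 .$$

*Proof.* The $\mathfrak z\mathfrak z$ block vanishes by the argument of Lemma 4.2. Call $\varepsilon$ and $b$ the other two blocks, and put $u=e^t$.

Let $Y$ be the Jacobi tensor with the same initial data as $e^{-tU}$. A suitable primitive of $(Y^*Y)^{-1}$ is
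$$\begin{pmatrix}u&0\\0&u^2/2\end{pmatrix}+\eta\begin{pmatrix}x&y\\y^T&0\end{pmatrix}+o(\eta).$$
The linearized Jacobi equation gives $\partial_u^3x=2u^{-2}\varepsilon$ and $\partial_u^4y=2u^{-5/2}b'$, where a prime denotes $d/dt$.

Expand the logarithm of (1) to second order between $u_1$ and $u_2$, and multiply by $(u_1-u_2)^2(u_1+u_2)$. The exact linear term and the terms $\log\det Y$ become sums of polynomials of degree at most 3 in one variable, with coefficients depending on the other. Modulo such sums, we get in the limit
$$(u_1+u_2)\langle x(u_1),x(u_2)\rangle+4\langle y(u_1),y(u_2)\rangle\equiv0 .$$
Apply $\partial_{u_1}^4\partial_{u_2}^4$. With $\alpha=e^{t/2}(\varepsilon'+2\varepsilon)$ and $\beta=e^{-t/2}(\varepsilon'-2\varepsilon)$, this gives
$$\langle\alpha(t_1),\beta(t_2)\rangle+\langle\beta(t_1),\alpha(t_2)\rangle+4\langle b'(t_1),b'(t_2)\rangle=0.\tag{11}$$

Let $t^je^{\lambda t}\varepsilon_0$ be the leading term of $\varepsilon$ at $+\infty$. The monomial $t^je^{(\lambda+1/2)t}$ does not occur in $\beta$. Taking its coefficient in both variables in (11) shows that it does not occur in $b'$. Taking it in one variable then gives $(\lambda+2)\langle\varepsilon_0,\varepsilon'-2\varepsilon\rangle=0$.

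So either $\lambda=-2$, or else $\lambda=2$, $j=0$ and $\varepsilon-e^{2t}\varepsilon_0\perp\varepsilon_0$. In the second case, subtracting $e^{2t}\varepsilon_0$ preserves (11). The same argument applies at $-\infty$, and $\varepsilon$ has the stated form. Finally (11) gives $b'=0$. ∎

## 5. Limits along geodesic rays

**Theorem 5.1.** *Let $c$ be a geodesic ray in $M$. As $t\to\infty$, the pair $(M,c'(t))$ converges to $(S,A)$ or to $(S,-A)$, where $S$ is a Damek–Ricci space with density $\theta$. There is an orthonormal frame along $c$, whose angular velocity tends to 0, in which all $\nabla^jR$ are Puiseux series in $e^{-t}$ with a common denominator.*

*Proof.* **Step 1: the limit is stationary.** Orthonormalize the columns of $Y_1$. In the resulting frame $Y_1$ is triangular and $Y_1'=\mathcal B(t)Y_1$. The symmetric part of $\mathcal B(t)$ is the shape operator of the sphere, and its skew part is the angular velocity up to sign. The shape operator is bounded, hence so is the triangular matrix $\mathcal B(t)$.

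By the Artin–Mazur theorem [BCR, 8.4.4], all derivatives of $G$ along $c$ lie in one finite extension of $\mathbb R(e^t)$. So $\mathcal B(t)$ and the components of all $\nabla^jR$ are bounded Puiseux series with a common denominator, and they converge. We get a limit $(M_\infty,c)$ carrying the Jacobi tensor $e^{t\mathcal B}$.

Write $\mathcal B=\mathcal U+\varpi$, with $\mathcal U$ symmetric and $\varpi$ skew. The eigenvalues of $\mathcal B$ are real, and at least $\frac12$ by (9). Lemma 4.1 gives $\mathcal U\le1$. So the eigenvalues are at most 1, and the eigenspace for 1, of dimension $k_1$ say, reduces $\mathcal B$.

Let $q=\int_0^\infty e^{-t\mathcal B}e^{-t\mathcal B^T}dt$ and $N(t)=q^{-1}e^{-t\mathcal B}qe^{-t\mathcal B^T}$. The eigenvalues of $N(t)$ are positive, and (1) gives
$$\det(1-N(t))=(1-e^{-t})^m(1-e^{-2t})^k .$$
Thus $\operatorname{tr}N=me^{-t}+O(e^{-2t})$. But $\operatorname{tr}N-k_1e^{-2t}$ is an exponential polynomial with exponents greater than $-2$. So $\operatorname{tr}N=me^{-t}+k_1e^{-2t}$, and $t=0$ gives $k_1=k$.

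Since $\operatorname{tr}\mathcal B=Q$, the other $m$ eigenvalues equal $\frac12$. The Riccati equation gives $\operatorname{tr}\mathcal U^2=\frac m4+k=\operatorname{tr}\mathcal B^2$, whence $\varpi=0$. Therefore all $\nabla^jR$ are parallel along $c$ in $M_\infty$, and $R_A=-U^2$ for $A=c'(0)$. By analyticity, $M_\infty$ has a one-parameter group of transvections along $c$.

**Step 2: the stable horosphere.** Let $H$ be the horosphere of $c$ through $c(0)$, which is analytic [RS2]. Flow along the geodesics asymptotic to $c$ and come back by a transvection. This defines a flow $\psi_t$ on $H$. In Poincaré–Dulac coordinates,
$$\psi_t(X,Z)=\bigl(e^{-t/2}X,\ e^{-t}(Z+tp(X))\bigr),\qquad p\text{ quadratic}.$$
Give $X$ weight 1 and $Z$ weight 2.

In parallel frames normalized at $+\infty$, the Jacobi operator along the geodesic from $y\in H$ is $-U^2+\mathcal E(\psi_ty)$, with $\mathcal E$ analytic and $\mathcal E(0)=0$. By Lemma 4.3, either $\mathcal E=0$, or its lowest part has weight 4 and lies in the $\mathfrak v\mathfrak v$ block. The stable Jacobi tensor is therefore
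$$(1+\kappa(\psi_ty))\,e^{-tU}\vartheta(y),$$
where $\kappa$ has the same property as $\mathcal E$, and $\vartheta$ is a coframe with $\psi_t^*\vartheta=e^{-tU}\vartheta$.

This relation forces $p=0$ and, after a change of coordinates, $\vartheta=(dX,\ dZ-\frac12[X,dX])$ for some skew bracket. If $\mathcal E=0$, the metric is that of the corresponding group $S$. In general, only the terms of $\kappa$ which are quadratic in $Z$ affect the curvature at $c(0)$. So $R$ differs from $R^S$ only by a term $E(Z,Z;X,X)$ in $R(X,Z,Z,X)$.

**Step 3: nearby geodesics.** In Fermi coordinates along $c$, the equations for a geodesic and a parallel frame are autonomous. Their linearization at $c$ has eigenvalues $0,\pm\frac12,\pm1$. Consider analytic families of solutions whose initial deviation from $c$ is $O(s)$, and $O(s^2)$ in the eigenspaces for $\pm1$. Rotate the frame so that the Jacobi operator is block diagonal at $t=0$.

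The coefficient of $s^j$ is an exponential polynomial with exponents in $[-\frac j2,\frac j2]$. By Lemma 4.3, the Jacobi operator is thus
$$-U^2+s^4(e^{2t}\varepsilon^++e^{-2t}\varepsilon^-)+O(s^5),\qquad\varepsilon^\pm\in S^2\mathfrak v.\tag{12}$$
The terms with the extreme exponent $\frac j2$ satisfy a closed system, which is nonresonant for $j\ge3$. So $\varepsilon^+$ depends only on the extreme terms for $j=1,2$. The same holds for $\varepsilon^-$ and the exponents $-\frac j2$, and these two sets of data can be prescribed independently.

Write $\varepsilon^\pm(V,Z)$ for the coefficients of the geodesics leaving $c(0)$ in the direction $A+sV+s^2Z$. Then Lemma 4.3 gives
$$\langle\varepsilon^+(V,Z),\varepsilon^-(V',Z')\rangle=0\qquad\text{for all }V,Z,V',Z'.\tag{13}$$
If $\varepsilon^-$ vanishes identically, then $\mathcal E=0$ in Step 2.

For a unit vector $V$, let $\Gamma$ be the Gram matrix of the vectors $J_aV$, $a\ge1$. By (12), the eigenvalues of $R_v$ near $-1$ do not move at order $\varphi^2$. By (5), this means that $E(\cdot,\cdot\,;V,V)=\frac12(\Gamma-1)$.

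Now (3) at $v=V$ gives $\operatorname{tr}\Gamma^2=\operatorname{tr}\Gamma$. At $v=Z$ it shows that the mean of $\Gamma$ over $V$ is 1. So the mean of $\operatorname{tr}(\Gamma-1)^2$ vanishes. Hence $S$ is a Damek–Ricci space, $E=0$, and $R=R^S$ at $c(0)$.

**Step 4: one of $\varepsilon^\pm$ vanishes.** For $S$ itself, $\varepsilon^-=0$, and $\varepsilon^+$ is
$$\varepsilon_0=-\tfrac34\,\mathcal C\operatorname{ad}_Z(V\otimes V)$$
by (8). Since $R=R^S$, (12) gives $\varepsilon^++\varepsilon^-=\varepsilon_0$ in $M_\infty$. This settles the case $k=1$, where $\varepsilon_0=0$, so let $k\ge2$.

By (3), $|R'_v|$ is the same in $M_\infty$ and in $S$. So the polynomial $R'_{sA+V+Z}$ has bidegree $(2,1)$ in $(V,Z)$, and it equals $2(\varepsilon^+-\varepsilon^-)(V,Z)$. As $R'_vv=0$, we get $\varepsilon^\pm(V,Z)V=0$. Hence $\varepsilon^\pm(V,Z)=\tilde W_Z^\pm(V\otimes V)$ for curvature tensors $W^\pm_Z$ on $\mathfrak v$, linear in $Z$. By (13),
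$$\tilde W^+_Z\tilde W^-_{Z'}=0\ \text{ on }S^2\mathfrak v,\qquad W_Z^+*W^-_{Z'}=0.\tag{14}$$

Define $D^\pm$ by $D^\pm_Z|_{\mathfrak v}=W^\pm_Z$ and $D^\pm_X(Z,X_1,X_2,X_3)=\frac12W^\pm_Z(X,X_1,X_2,X_3)$. The other components are given by the curvature symmetries or are zero. These tensors satisfy both Bianchi identities and have Jacobi forms $2\varepsilon^\pm$. So $\nabla R$ equals $D^+-D^-$ in $M_\infty$, and $D^++D^-$ in $S$.

Take the Laplacian of (4) in both manifolds. Since $\Delta R$ is a function of $R$, we obtain $\sum_i\Psi(R,D_i^+,D_i^-)=0$. By (14), all blocks of $\sum_i\tilde D_i^+\tilde D_i^-$ vanish except the one on $\Lambda^2\mathfrak v$, which is $\frac32\sum_a\tilde W_a^+\tilde W_a^-$. Therefore
$$\sum_{a,b\ge1}\Bigl(\operatorname{tr}_{\Lambda^2}\bigl(C_b\tilde W_a^+\tilde W_a^-\bigr)+\langle\tilde W_a^+J_b,\tilde W_a^-J_b\rangle\Bigr)=0.\tag{15}$$

Next we find the symmetries of $W^\pm$. Let $W_Z=W_Z^++W_Z^-$ and $|Z|=1$. Let $\Pi$ be the orthogonal projection of $S^2\mathfrak v$ onto the span of the values of $\varepsilon^+$. It commutes with $\tilde W_Z=-\frac34\mathcal C\operatorname{ad}_Z$, and its range is orthogonal to $\ker\mathcal C$.

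As $\operatorname{ad}_Z$ anticommutes with $\mathcal C$, the square of $\tilde W_Z$ is a multiple of $\mathcal C^2(1-C_Z)$. So $\Pi$ commutes with the support projection of this operator, hence with $C_Z$, with $\mathcal C$ and with $\operatorname{ad}_Z$. Consequently $W^\pm$ share two properties of $W$:

- $W^\pm_Z$ has type $(4,0)+(0,4)$ with respect to $J_Z$;
- for a unit vector $T\in\mathfrak z$, the isometry $J_T$ maps $W^\pm_Z$ to $W^\pm_{2\langle Z,T\rangle T-Z}$.

The traces in (15) now vanish. For $b=a$, we have $C_a=-1$ on the range of $\tilde W^\pm_a$. For $b\ne a$, $C_b$ anticommutes with both symmetric operators $\tilde W_a^\pm$.

Also $\tilde W_a^\pm J_a=0$. For orthonormal $Z,T$, write $\tilde W^\pm_ZJ_T=J_ZJ_T\rho^\pm$. By the second property, $\rho^\pm$ commutes with the Clifford algebra and does not depend on $(Z,T)$. It is symmetric, and (15) becomes $\operatorname{tr}\rho^+\rho^-=0$.

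The tensor $W_Z$ is a multiple of the derivative of $\sum\mathcal R^{J_a}$ under the rotations $e^{\tau J_Z}$. Any curvature tensor $W'$ satisfies $W'*\mathcal R^J=6\,\tilde W'(J)J^T$. By the first property, $\tilde W_Z^\pm(J_ZJ_T)=J_T\rho^\pm$. Therefore
$$W_Z^\pm*W_Z^\pm=W_Z^\pm*W_Z=\mathrm{const}\cdot\rho^\pm,$$
with the same constant for both signs. These operators are nonnegative and their product has trace zero. So $W^+$ and $W^-$ are supported on orthogonal Clifford submodules $\mathfrak v^+$ and $\mathfrak v^-$.

Suppose that both are nonzero, and take nonzero $V^\pm\in\mathfrak v^\pm$. The mixed block of $\varepsilon_0(V^++V^-,Z)$ vanishes:
$$\sum_{a\ge0}J_aV^+\otimes J_aJ_ZV^-=-\sum_{a\ge0}J_aJ_ZV^+\otimes J_aV^- .$$
So the vectors $J_aV^+$ and the vectors $J_aJ_ZV^+$ span the same space. Then $\mathcal C(V^+\otimes V^+)$ commutes with $J_Z$, and $\varepsilon_0(V^+,Z)=0$. This gives $W^+=0$, a contradiction.

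If $\varepsilon^-=0$, then $(M_\infty,A)=(S,A)$ by Steps 2 and 3. If $\varepsilon^+=0$, we apply this to the reversed geodesic. ∎

## 6. Rigidity of a limit

**Theorem 6.1.** *If $k=1$, then $M$ is a complex hyperbolic space.*

*Proof.* By [Wa] we may assume $n\ge6$. Change the sign of all curvature tensors, so that $R_0=-R^S=\frac14(\mathcal I+\mathcal R^J)$, where $J$ is the complex structure. Put $\mu=\frac{n+2}4\ge2$.

The eigenvalues of $\tilde R_0$ are $\mu,\frac12,0$ on $\mathbb RJ$, $\Lambda_0^{1,1}$ and the $(2,0)+(0,2)$ forms. They are $\frac12,-1$ on traceless symmetric tensors. For Ricci flat $\delta$ we have $\langle R_0,\delta\rangle=\frac38\langle\tilde\delta J,J\rangle$, whence
$$\operatorname{tr}_{\Lambda^2}\tilde R_0^2\tilde\delta=\bigl(\tfrac12+\tfrac23\mu\bigr)\langle R_0,\delta\rangle,\qquad\operatorname{tr}_{S^2}\tilde R_0^2\tilde\delta=-\tfrac32\langle R_0,\delta\rangle .$$

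Suppose that curvature tensors $R_0+\delta_j$ of $M$ tend to $R_0$, with $\delta_j\ne0$ orthogonal to the $O(n)$-orbit of $R_0$. As $|R|$ is constant, $\langle R_0,\delta_j\rangle=-\frac12\|\delta_j\|^2$. By (4), a limit $\delta$ of $\delta_j/\|\delta_j\|$ satisfies
$$\Psi(R_0,\delta,\delta)=9\mu+12\ge30 .$$

By Lemma 4.2, $\delta$ has zero holomorphic sectional curvature. So $\delta(x,\bar y,x',\bar y')$ is skew in $x,x'$, for vectors of type $(1,0)$. By the Bianchi identity, $\delta(x,x',\bar y,\bar y')=2\delta(x,\bar y,x',\bar y')$. The $(1,1)$ part of $\tilde\delta J$ is then a multiple of the Ricci tensor, and vanishes. Its other part vanishes by orthogonality to the orbit.

Decompose $\delta$ into types $(4,0)+(0,4)$, $(3,1)+(1,3)$ and $(2,2)$. The restriction of $\tilde\delta$ to $\Lambda^{1,1}$ carries respectively the fractions $0$, $\frac12$ and $\frac13$ of their squared norms. Hence
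$$\operatorname{tr}_{\Lambda^2}\tilde R_0\tilde\delta^2\le\tfrac14,\qquad \operatorname{tr}_{S^2}\tilde R_0\tilde\delta^2\ge-3,\qquad\Psi(R_0,\delta,\delta)\le\tfrac{27}4+21<30,$$
a contradiction.

So the orbit of $R_0$ is isolated among the curvature tensors of $M$. By Theorem 5.1 and connectedness, it contains all of them. Then $|\nabla R|$ is the same as in $S$, namely 0. ∎

The *linearized curvature* of a symmetric tensor $h$ on $S$ will be computed in the left invariant frame multiplied by $1-h/2$. We call $h$ *trivial* if it is a Lie derivative of the metric.

**Lemma 6.2.** *Let $h=a^\lambda h_0$, with $h_0$ left invariant and $h_0(A,\cdot)=0$, solve the linearized Einstein equation on $S$.*

*(a) If $0<\lambda<Q$, then $h=0$.*

*(b) If $\lambda<0$ and the linearized curvature lies in $\mathcal W$, then $h$ is trivial. This remains true if $h_0$ is a polynomial in $\log a$.*

*Proof.* Put $t=-\log a$. The shape operator $U$ of the $N$-orbits varies by $-\frac\lambda2h$, and its covariant $t$-derivative varies by $\frac{\lambda^2}2h-\frac12[U,[U,h]]$. It follows that the $\mathfrak{vv}$, $\mathfrak{zz}$ and $\mathfrak{vz}$ blocks of $R'_A$ vary by those of $\pm\frac12h$, multiplied respectively by
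$$\lambda^2(\lambda-1),\qquad\lambda^2(\lambda-2),\qquad(\lambda^2-\tfrac14)(\lambda-\tfrac32).\tag{16}$$

Let $Lh$ be the variation of the Ricci operator of $N$. If $\beta$ denotes the bracket of $\mathfrak n$, the usual formula for nilpotent groups gives $\langle Lh,h\rangle=\frac14|h\cdot\beta|^2$. The Einstein equation yields
$$Lh+\tfrac\lambda2(Q-\lambda)h+\tfrac12[U,[U,h]]+\tfrac\lambda2(\operatorname{tr}h)U=0,\qquad\operatorname{tr}Uh=\tfrac\lambda2\operatorname{tr}h .$$
Taking the inner product with $h$ proves (a).

On the $\mathfrak{vz}$ block we have $L=\frac Q4$, and the equation reads $(\lambda+\frac12)(\lambda-Q-\frac12)h=0$. The root $-\frac12$ is simple. It corresponds to a linear shear of the coordinates of $N$, which is trivial.

For the diagonal blocks it is enough to treat the highest power of $\log a$. The planes $(A,Z)$ in (10) give $\lambda(\lambda-2)h|_{\mathfrak z}=0$. So $h|_{\mathfrak z}=0$, and then $\operatorname{tr}h=0$. On $\mathfrak v$ we have $Lh=\sum_ah^a$, where $h^a=\frac12(h+C_ah)$.

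The planes $(V,J_aV)$ are limits of planes in (10), and they give $(\lambda+3)h^a=0$. If $\lambda\ne-3$, then $Lh=0$ and so $h=0$. If $\lambda=-3$, then $h=0$ because $L\le k<\frac32(Q+3)$. ∎

**Theorem 6.3.** *If $k\ge2$ and $M$ converges to $(S,A)$ along some ray, then $M$ is isometric to $S$.*

*Proof.* Let $\mathcal H$ be the space of formal power series $h$ at the origin of $S$ which solve the linearized Einstein equation and whose linearized curvature lies in $\mathcal W$. Let $\mathcal G\subset\mathcal H$ consist of the trivial ones. The Killing fields of $S$ act on $\mathcal H/\mathcal G$. Let $\mathcal A$ be the one which generates the left translations by $\exp tA$.

**Step 1: $\mathcal H/\mathcal G$ is finite dimensional.** We claim that if $\zeta\ne0$ is a complex covector and $\delta\in\mathcal W\otimes\mathbb C$ satisfies $\zeta\wedge\delta=0$, then $\delta=0$. Such a tensor has the form
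$$\delta(x,y,y,x)=f\bigl(\zeta(x)y-\zeta(y)x\bigr),$$
for a quadratic form $f$ on $\ker\zeta$. We must show that $f=0$.

Suppose first that $\zeta$ does not vanish on $\mathbb CA\oplus\mathfrak v$. By (10), $f(w+J_wV)=0$ whenever $w+J_wV\in\ker\zeta$ and $\zeta(A+V)\ne0$. A generic vector of $\ker\zeta$ has a non-null component $w$ in $\mathfrak e$, because $\dim\mathfrak e\ge3$. So it can be written $w+J_wV$. If $\zeta(A+V)$ vanished for all these vectors, then $\zeta|_{\mathfrak v}$ would be a common eigenvector of $J_1$ and $J_2$, which anticommute. Hence $f=0$.

Suppose next that $\zeta$ vanishes on $\mathbb CA\oplus\mathfrak v$. The first condition in (10) shows that $f$ vanishes there too. The second gives $f(w)=0$ and $f(w,J_wV)=0$ for $w\in\mathfrak e\cap\ker\zeta$. Since $J_w$ is invertible for generic such $w$, again $f=0$.

By the Nullstellensatz, the $\mathcal W$-valued polynomial solutions of the flat second Bianchi identity thus have bounded degree. If $h\in\mathcal H$ vanishes to high order, its lowest term therefore has zero flat linearized curvature, and can be removed by an element of $\mathcal G$. Iterating, we get $h\in\mathcal G$.

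**Step 2: $\mathcal A$ has no negative eigenvalue on $\mathcal H/\mathcal G$.** The Killing fields in $\mathfrak n$ lower eigenvalues by $\frac12$ or 1. By Step 1, we would otherwise find a nonzero $\mathfrak n$-invariant class with eigenvalue $\lambda<0$.

Let $\mathfrak k$ be the algebra of Killing fields. Formal vector fields form an acyclic $\mathfrak n$-module, by the Poincaré lemma. So the obstruction to an $\mathfrak n$-invariant representative lies in $H^1(\mathfrak n,\mathcal G)=H^2(\mathfrak n,\mathfrak k)$. The eigenvalues of $\mathcal A$ on $\mathfrak k$ are at least $-1$, since Killing fields are Jacobi fields along the axis. On $\Lambda^2\mathfrak n^*\otimes\mathfrak k$ they are therefore nonnegative, and the obstruction vanishes.

An invariant representative $h$ can be normalized by $h(A,\cdot)=0$. It then solves an ordinary differential equation with constant coefficients in $\log a$. Its component with exponent $\lambda$ represents our class, and it is trivial by Lemma 6.2(b).

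**Step 3.** Let $\gamma_t$ be the Taylor series of the metric of $M$ in normal coordinates at $c(t)$, for the frame of Theorem 5.1. If $\gamma_t\neq\gamma_S$, then
$$\gamma_t=\gamma_S+e^{\lambda t}h+\cdots,\qquad\lambda<0,\quad h\ne0 .$$
If $h$ is trivial, it comes from an infinitesimal rotation, because $S$ is homogeneous. We then remove it by rotating the frame. If this can be repeated indefinitely, the scalar invariants of $M$ along $c$ are Puiseux series which agree with those of $S$ to all orders, and $M$ is isometric to $S$.

Otherwise we may assume that $h$ is not trivial. It solves the linearized Einstein equation. Suppose that its linearized curvature has, modulo $\mathcal W$, a first nonzero Taylor term of degree $j$. Consider suitable points at distance $r=e^{-\epsilon t}$ from $c(t)$, with $\epsilon$ small. By Taylor's formula and bounded geometry, $R-R^S$ is $O(e^{\lambda t})$ there, and its distance to $\mathcal W$ is at least a multiple of $e^{\lambda t}r^j$. This contradicts Lemma 4.2. So $h\in\mathcal H$.

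Finally $\frac d{dt}\gamma_t=\mathcal L_{\xi_t}\gamma_t$, where the formal vector field $\xi_t$ describes the motion of the normal coordinates. Its coefficients are Puiseux series, and it tends to $\mathcal A$ because the angular velocity tends to 0. The coefficient of $e^{\lambda t}$ gives $\mathcal L_{\mathcal A}h\equiv\lambda h$ modulo $\mathcal G$. This contradicts Step 2. ∎

## 7. The classification

If $S$ is symmetric, then $(S,-A)$ is isometric to $(S,A)$. So it remains to treat the following situation:

$(*)$ *along every ray, $M$ converges to some $(S,-A)$ with $S$ nonsymmetric.*

For $k=3$, we write $\mathfrak v=\mathfrak v_+\oplus\mathfrak v_-$ for the eigenspaces of $J_1J_2J_3$, of dimensions $m_+\ge m_-$. Then $S$ is nonsymmetric if and only if $m_->0$.

**Lemma 7.1.** *Under $(*)$, we have $k=3$ and $m_+\ge8$.*

*Proof.* Consider the compact space of isometry classes of pairs $(M',v)$, where $M'$ is harmonic with density $\theta$ and $v$ is a unit vector. The geodesic flow acts on it. By Theorem 5.1, each orbit converges in both directions to one of the finitely many fixed points $(S,\pm A)$.

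For nonsymmetric $S$, the two points $(S,\pm A)$ are distinct by (8). An orbit which tends to $(S,A)$ lies in $S$ by Theorem 6.3. It is then constant, because along all other geodesics of $S$ the velocity tends to $-A$. Reversing time, no nonconstant orbit emanates from $(S,-A)$.

It follows that $(S,-A)$ is Lyapunov stable. Otherwise, the first exit points from a small neighborhood would accumulate at a point whose backward orbit stays in that neighborhood.

By $(*)$ and compactness, all normal vectors of a large geodesic sphere are thus close to a single $(S,-A)$. The pair $(R^S,A)$ determines the bracket of $\mathfrak n$. So the structure group of $TS^{n-1}$ reduces to the group $K$ of orthogonal automorphisms of $\mathfrak n$.

A subbundle of $TS^{n-1}$ of rank $j\le\frac{n-1}2$ yields $j$ independent vector fields [St, 27.16]. By Adams [Ad], such fields exist only if $n$ is divisible by the dimension $d_j$ of the irreducible modules of the Clifford algebra with $j$ generators. Thus $d_k$ divides $n$, as well as $m$. So it divides $k+1$, and $k\in\{3,7\}$.

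Let $k=7$. Then $n=8(p+q+1)\ge24$, and the identity component of $K$ is covered by $\mathrm{Spin}(7)\times SO(p)\times SO(q)$. Each factor acts by a direct sum of representations of dimension at most $r=\max(8,p,q)$. Block sums induce addition on homotopy groups, so the clutching class of $TS^{n-1}$ comes from $\pi_{n-2}(SO(r))$. This gives $n-1-r\ge\frac23n-1$ vector fields, which is too many by [Ad].

Finally, if $k=3$ and $m_\pm=4$, we would get four vector fields on $S^{11}$, which is impossible as well. ∎

**Lemma 7.2.** *The situation $(*)$ does not occur.*

*Proof.* We show that it implies that $M$ is isometric to $S$. This is absurd, since $S$ has a ray with limit $(S,A)$.

**Step 1: the structure at infinity.** On some open set of directions, $G$ is a Puiseux series in $e^{-t}$ with analytic coefficients [Pa]. Along each ray, the matrix $\mathcal B(t)$ in the proof of Theorem 5.1 tends to $U$ exponentially. So, with a relative error which is a Puiseux series without constant term, the metric is
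$$\hat g=dt^2+e^tg_H+e^{2t}g_Z .$$
Here $g_Z$ has rank 3 and kernel $H$, and $g_H$ is a metric on $H$. At each point these data, with the Levi bracket, are those of $\mathfrak n$. Solving the eikonal equation in Puiseux series, we can change $t$ so as to replace $(g_H,g_Z)$ by $(e^fg_H,e^{2f}g_Z)$ for any analytic $f$, keeping the geodesic form of the metric to any given order.

Put $I_a=\pm J_a$ on $\mathfrak v_\pm$. These operators make $\mathfrak v$ a quaternionic space, and $\mathfrak n$ is the quaternionic Heisenberg algebra of signature $(p,q)=(\frac{m_+}4,\frac{m_-}4)$. Thus $H$ is a quaternionic contact structure of this signature.

We use the following facts [CS, 4.3.3 and Chapter 5]. Since $m>4$, the only harmonic curvature $W$ of $H$ has weight 2 and lies in $S^4E$, where $\mathfrak v\otimes\mathbb C=E\otimes\mathbb C^2$. If $W=0$, then $H$ is locally the flat model of $Sp(p+1,q+1)$. Each scale determines a complement of $H$, which we use to define $\hat g$.

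In normal coordinates at a point, and for a suitable scale, the structure is therefore given up to weight 2 by
$$g_Z=\sum(dZ_a+\beta_a)^2,$$
where the $d\beta_a$ are the Kähler forms of a pseudo-hyperkähler 2-jet with curvature $W$. In a frame of $H$ adapted to this jet, $g_H=e^\phi$. The symmetric operator $\phi$ commutes with the $I_a$, exchanges $\mathfrak v_+$ and $\mathfrak v_-$, and vanishes at the origin.

View $\phi$ as a quaternionic matrix from $\mathfrak v_+$ to $\mathfrak v_-$. A change of normal coordinates adds to its linear part any term
$$\alpha X_+^*+X_-\alpha'^*,\qquad\alpha\in\mathfrak v_-,\ \alpha'\in\mathfrak v_+.\tag{17}$$
Put $T_X=\partial_X\phi(0)$, and $B_\pm(X,X')=T_XX'$ for $X,X'\in\mathfrak v_\pm$. By (17), we may assume that $B_\pm$ are traceless.

Let $\eta=e^{-t/2}$. By the formulae of Gauss, Codazzi and O'Neill, the term $\delta_1$ of order $\eta$ in the curvature of $\hat g$ has only the components $\pm\frac12\langle(\nabla_XJ_Z)X',X''\rangle$. Here $\nabla$ is the connection of $g_H$. Since the forms $d\beta_a$ are closed, they are coclosed, so $\delta_1$ is Ricci flat.

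Apply Lemma 6.2(a) to the leading term of $g-\hat g$, with frozen coefficients. It shows that
$$g=\hat g+\eta^2h+o(\eta^2),\qquad R=R^S+\eta\delta_1+\eta^2\delta_2+o(\eta^2).$$

**Step 2: $B_\pm=0$.** We compute traces which are invariant under $Sp(p)\times Sp(q)\times Sp(1)$. The tensor $W$ and the vertical derivative of $\phi$ have no invariant component, so they do not contribute. Likewise we may take $h$ scalar on $\mathfrak z$, $\mathfrak v_+$ and $\mathfrak v_-$. By (3) at $v=\partial_t$, it vanishes on $\mathfrak z$. Write $h=-2c_\pm$ on $\mathfrak v_\pm$.

Let $K$ be the curvature form of $g_H$. The formulae of Gauss and O'Neill show that $\delta_2$ has no trace on the planes $(\partial_t,X)$ and $(Z,X)$. For orthonormal $X,X'$ in $\mathfrak v_+$ or $\mathfrak v_-$, it equals
$$K(X,X')-c_\pm\bigl(1+3|[X,X']|^2\bigr).$$
On mixed planes it equals $K(X,X')-\frac12(c_++c_-)$. On the plane $(V,J_aV)$ it equals $K(V,J_aV)-4(c_+|V_+|^2+c_-|V_-|^2)|V|^2$.

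At order $\eta^2$, the first two formulae (3) at $v=V$ give
$$\sum_a\Bigl(K(V,J_aV)-\tfrac13|(\nabla_VJ_a)V|^2\Bigr)=12\,\bigl(c_+|V_+|^2+c_-|V_-|^2\bigr)|V|^2.\tag{18}$$

Define $\Gamma$ by $2\langle\Gamma(X,X'),X''\rangle=\langle T_XX'+T_{X'}X,X''\rangle-\langle T_{X''}X,X'\rangle$. Then
$$\begin{aligned}K(X,X')={}&\partial_X\partial_{X'}\phi(X,X')-\tfrac12\partial_X^2\phi(X',X')-\tfrac12\partial_{X'}^2\phi(X,X)\\&+\tfrac12\bigl(\langle T_XX,T_{X'}X'\rangle+\langle T_XX',T_{X'}X\rangle-|T_XX'|^2-|T_{X'}X|^2\bigr)\\&+|\Gamma(X,X')|^2-\langle\Gamma(X,X),\Gamma(X',X')\rangle,\\(\nabla_VJ)V={}&-T_VJV+\Gamma(V,JV)-J\,\Gamma(V,V).\end{aligned}$$

For $B=B_\pm$ and $I=I_a$, let $\tau B$ be the transpose of $B$, and let $\sigma_aB=\sigma B=B(I\cdot,I\cdot)$. Put $\mathsf n=|B|^2$ and $\mathsf d=\langle\tau B,B\rangle$. From $B(X,IX')=IB(X,X')$ we get $\langle\sigma B,B\rangle=0$ and $\langle\sigma\tau B,B\rangle=-\mathsf d$. The projection $\pi=\frac14(1+\sum\sigma_a)$ thus satisfies $|\pi B|^2=\mathsf n/4$ and $\langle\tau\pi B,\pi B\rangle=-\mathsf d/2$. Hence
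$$|\mathsf d_\pm|\le\tfrac12\mathsf n_\pm.\tag{19}$$

Let $u=\sum\partial_X\partial_{X'}\phi(X,X')$, where $X,X'$ run over orthonormal bases of $\mathfrak v_+,\mathfrak v_-$. The sum of $K$ over $\mathfrak v_\pm\times\mathfrak v_\pm$ is $\mathsf d_\pm-\frac12\mathsf n_\pm$. Its sum over $\mathfrak v_+\times\mathfrak v_-$ is $u-\frac12(\mathsf d_++\mathsf d_-)$. So the Einstein equation gives
$$\mathsf d_\pm-\tfrac12\mathsf n_\pm-c_\pm m_\pm(m_\pm+8)+u-\tfrac12(\mathsf d_++\mathsf d_-)-\tfrac12(c_++c_-)m_+m_-=0.\tag{20}$$

For $V\in\mathfrak v_\pm$, each summand in (18) equals
$$-\tfrac13\bigl(|B(V,V)|^2+|B(IV,V)|^2\bigr)+\tfrac43\langle B(IV,V),B(V,IV)\rangle .$$
Averaging over the unit sphere, we get
$$c_\pm=-\frac{\mathsf n_\pm-\mathsf d_\pm}{6m_\pm(m_\pm+2)}.\tag{21}$$

Next take the part of a summand which has bidegree $(2,2)$ in $(V_+,V_-)$, and sum it over orthonormal bases. The second derivatives of $\phi$ contribute $8u$. Each $B_\pm$ contributes
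$$-\mathsf n+\tfrac14|(1-\sigma-2\tau)B|^2-\langle(1-\tau)B,(\sigma+\tau)B\rangle-\tfrac13\bigl|(1-\sigma)(\tfrac12-\tau)B\bigr|^2=\tfrac23\mathsf n-\tfrac83\mathsf d .$$
Therefore
$$4(c_++c_-)m_+m_-=8u+\tfrac23(\mathsf n_++\mathsf n_-)-\tfrac83(\mathsf d_++\mathsf d_-).\tag{22}$$

Eliminating $u$ and $c_\pm$ from (20)–(22) yields
$$\mathsf d_\pm-\tfrac12\mathsf n_\pm+\frac{m_\pm+8}{6(m_\pm+2)}(\mathsf n_\pm-\mathsf d_\pm)=\tfrac1{12}(\mathsf n_++2\mathsf d_++\mathsf n_-+2\mathsf d_-).$$
The fraction is at most $\frac13$, since $m_\pm\ge4$. So
$$3(\mathsf n_\pm-2\mathsf d_\pm)+(\mathsf n_\mp+2\mathsf d_\mp)\le0 .$$
By (19), $\mathsf n_\pm=0$. Then (21) and (22) give $c_\pm=0$ and $u=0$.

**Step 3: the structure at infinity is that of $S$.** By Step 2, the horizontal covariant derivative of the splitting of $H$ is of the trace type (17) at every point. Differentiate once more and antisymmetrize. This expresses the off-diagonal block of $W(X,X')$, equivariantly under $Sp(p)\times Sp(q)$, in terms of tensors of degree at most 2 in $E=E_+\oplus E_-$. Such tensors contain none of the irreducible representations $S^iE_+\otimes S^{4-i}E_-$. So the components of $W$ with $1\le i\le3$ vanish.

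Now $\delta_1=0$, and Lemma 4.2 gives $\delta_2(V,J_aV,J_aV,V)=0$. For $V\in\mathfrak v_\pm$, the $S^4E_\pm$ component of this polynomial comes from $W$ alone and determines the corresponding component of $W$. Hence $W=0$, and $H$ is flat.

Let $\mathcal G_d$ be the space of polynomials of weight $d$ by which $\mathfrak{sp}(p+1,q+1)$ varies the zero field $\phi$. It is given by (17) for $d=1$, and it is zero for $d\ge3$. Suppose that, at each point, $\phi$ starts with a term $\phi_d$ of weight $d\ge2$, in flat coordinates which depend analytically on the point. Differentiating with respect to the point gives $\partial_X\phi_d\in\mathcal G_{d-1}$ for all $X\in\mathfrak v$. Here $\partial_X$ generates left translations, and these commute up to vertical derivatives.

Let $d=2$, and write $\partial_X\phi_2=\alpha(X)X_+^*+X_-\alpha'(X)^*$. We compare the two orders of differentiation.

- Two quaternionically orthogonal vectors of $\mathfrak v_+$ exist since $m_+\ge8$. They give $\alpha|_{\mathfrak v_+}=0$. All vertical derivatives of $\phi_2$ then vanish.
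- Two vectors on a quaternionic line in $\mathfrak v_-$ give $\alpha'(Xz)^*=z\,\alpha'(X)^*$ for all $z\in\mathbb H$. As $\mathbb H$ is not commutative, $\alpha'|_{\mathfrak v_-}=0$.
- A mixed pair then gives $\phi_2=X_-zX_+^*$ for some $z\in\mathbb H$.

The space $\mathcal G_2$ is nonzero and of this form, so by $Sp(1)$-equivariance it corresponds to imaginary $z$. Since $u=0$, our $z$ is imaginary. So $\phi_2$ can be removed.

Let $d=3$, and write $\partial_X\phi_3=X_-z(X)X_+^*$. Two quaternionically orthogonal vectors of $\mathfrak v_+$ give $z|_{\mathfrak v_+}=0$, and a mixed pair then gives $z=0$. So $\phi_3=0$. For $d\ge4$, $\phi_d=0$ at once. By analyticity, $\phi=0$ in suitable coordinates.

**Step 4.** In the corresponding scale, $\hat g$ is the metric of $S$. Suppose that $g-\hat g$ has a nonzero leading term, with exponent $\lambda$. By Lemma 6.2(a), $\lambda\ge Q>2$. By (16), the Jacobi operator along the vertical geodesics then has a nonconstant leading perturbation with exponent $-\lambda$. This contradicts Lemma 4.3.

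So $g=\hat g$ to all orders. The scalar invariants of $M$ are Puiseux series, so they equal those of $S$, and $M$ is isometric to $S$. ∎

**Theorem 7.3.** *Up to scaling, a complete simply connected harmonic manifold is isometric to a Euclidean space, a symmetric space of rank one or a Damek–Ricci space.*

*Proof.* The compact case is Szabó's theorem [Sz]. In the noncompact nonflat case, the density is given by Theorem 3.4. If $m=0$, the curvature is constant. If $k=1$, we apply Theorem 6.1. If $k\ge2$, then Theorem 5.1 and Lemma 7.2 provide a ray along which the manifold converges to some $(S,A)$, and we apply Theorem 6.3. ∎

**Corollary 7.4.**

*(a) Every complete harmonic manifold is locally homogeneous. If its universal cover is noncompact, it has nonpositive curvature.*

*(b) The Lichnerowicz conjecture holds for complete manifolds of dimension $n$ if and only if there is no nonsymmetric Damek–Ricci space of dimension $n$. In particular it holds for $n=6,8,9,10$.*

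*(c) The explicit solutions of the shifted wave equation in [AMPS] apply, after scaling, to every nonflat noncompact simply connected harmonic manifold. In odd dimension they satisfy Huygens' principle.*
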